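\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sol}{Sol}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\Qur}{\Q_p^{\mathrm{ur}}}
\newcommand{\bF}{\mathbf{F}}
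\newcommand{\sE}{\mathsf{E}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\cK}{\mathcal{K}}

\title{Specialization of algebraic cycles in one-parameter families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that linearly independent algebraic cycles in a one-parameter family remain linearly independent on all but finitely many fibers, provided that their normal functions are independent in an irreducible variation of Hodge structure which is not isotrivial and does not come from a Shimura curve. In level at least three this holds modulo algebraic equivalence. In particular, the exceptional set in Griffiths' theorem on Lefschetz pencils is finite. The proof studies the relation that a dependence imposes on the $p$-adic solutions of the Gauss--Manin connection at all conjugates of the parameter.
\end{abstract}

\section{Introduction}

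\subsection{Silverman's specialization theorem}

The starting point of this paper is the following result from 1983.

\begin{theorem}[Silverman, \cite{Sil}]
Let $A\to S$ be an abelian scheme without isotrivial part over a curve, both defined over $\overline{\Q}$. Then the points $s\in S(\overline{\Q})$ at which $A(S)\to A_s(\overline{\Q})$ is not injective have bounded height.
\end{theorem}

For elliptic surfaces of positive rank there are infinitely many such points. If the generic fiber is geometrically simple of dimension at least two, there are only finitely many. This was proved by Barroero and Capuano \cite{BC}, after work of Masser and Zannier \cite{MZ} on the torsion values of one section. To pass from one section to several, one has to control linear relations whose coefficients vary with $s$. This is done by bounding the coefficients in terms of the degree of $s$, using lower bounds for the N\'eron--Tate height.

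\subsubsection{Cycles of higher codimension}

For a smooth projective variety $X$, let $\Griff^a(X)$ be the group of homologically trivial cycles of codimension $a$ modulo algebraic equivalence. All cycle groups in this paper have rational coefficients. The first nonzero elements of these groups were found by specializing a cycle in a family.

\begin{theorem}[Griffiths, \cite{Gri}]\label{thm:griffiths}
Let $Y$ be a smooth complex projective variety of dimension $2a\geq4$, and let $(X_s)$ be a Lefschetz pencil of hypersurface sections of large degree. Let $Z_1,\dots,Z_r$ be cycles of codimension $a$ on $Y$ whose cohomology classes are primitive and linearly independent. Then their restrictions are linearly independent in $\Griff^a(X_s)$ for all $s$ outside a countable set.
\end{theorem}

When the pencil is defined over $\overline{\Q}$, this countable set could a priori contain every algebraic point. The open image theorem of Cadoret and Tamagawa \cite{CT} shows that it has finitely many points of each degree. More recently, Kerr and Tayou \cite{KT} studied the positive-dimensional part of the torsion locus of a normal function. Hain \cite{Hain} and Gao and Zhang \cite{GZ} showed that the Ceresa cycle has at most countably many torsion values on a dense open subset of $\mathcal M_g$, and \cite{GZ} also proves a Northcott property for its height. These results do not bound the degree of an exceptional point. The method of \cite{BC} is not available either, since intermediate Jacobians are not algebraic and no substitute for the lower bounds on heights is known.

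\subsection{Our main result}

Let $S$ be a smooth connected complex algebraic curve and $f:X\to S$ a smooth projective morphism. Let $\CH^a(X)_{\hom}$ be the space of cycles on $X$ that are homologically trivial on the fibers. Let $V$ be the cokernel of a map to $R^{2a-1}f_*\Q(a)$ induced by a relative algebraic correspondence from another smooth projective family. The zero map is allowed. Then $V$ is a polarizable variation of Hodge structure of weight $-1$, and there is a cycle class map
\[
\cl_V:\CH^a(X)_{\hom}\longrightarrow H^1(S,V).
\]
Let $G$ be the identity component of the Zariski closure of the monodromy group of $V_\C$.

\begin{definition}\label{def:large}
We say that $V$ has \textbf{large monodromy} if $G$ acts irreducibly on a fiber of $V_\C$, and the $G$-orbit of the Hodge flag of that fiber has dimension at least $2$.
\end{definition}

The second condition excludes isotrivial variations and those that come from Shimura curves. Both conditions hold if $G$ is the full symplectic group and $\rk V\geq4$. For such $V$, the class $\cl_V(Z)$ vanishes exactly when the normal function of $Z$ in the intermediate Jacobians of $V$ is torsion. As usual, $V$ has \emph{level at least three} if $F^{-1}V\neq V$.

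\begin{theorem}\label{thm:main}
Assume that $V$ has large monodromy, and let $\Gamma\subset\CH^a(X)_{\hom}$ be a finite-dimensional subspace. Then there is a finite set $\Sigma\subset S(\C)$ such that the following hold for all $s\notin\Sigma$ and all $Z\in\Gamma$ with $\cl_V(Z)\neq0$.
\begin{enumerate}
\item The cycle $Z_s$ is nonzero in $\CH^a(X_s)$.
\item If $V$ has level at least three, then $Z_s$ is nonzero in $\Griff^a(X_s)$.
\end{enumerate}
In particular, if $\cl_V$ is injective on $\Gamma$, then specialization is injective on $\Gamma$ outside $\Sigma$.
\end{theorem}

The set $\Sigma$ is the same for all $Z\in\Gamma$. No assumption is made on the degenerations of the family or on its field of definition.

\begin{cor}\label{cor:pencil}
In Theorem \ref{thm:griffiths} the exceptional set is finite. More generally, this holds for every Lefschetz pencil on $Y$ whose vanishing cohomology has level at least three.
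\end{cor}

\begin{remark}
1. The planes in the Fermat quintic fourfold give $400$ independent primitive classes \cite{Ran}. So in any Lefschetz pencil of its hyperplane sections, all but finitely many members are quintic threefolds on which these classes span a subspace of dimension $400$ in $\Griff^2$.

2. Take a family of curves of genus $g\geq3$ whose monodromy is Zariski dense in $\mathrm{Sp}_{2g}$. Both parts of Theorem \ref{thm:main} apply to $1$-cycles on the Jacobians, with $V$ the primitive quotient of $\bigwedge^3H_1$, suitably twisted. This includes any finite-dimensional space of cycles containing the Ceresa cycle.
\end{remark}

\subsubsection{Connection to unlikely intersections}

The vanishing of a normal function is a condition of codimension $\frac12\rk V\geq2$. Theorem \ref{thm:main} is therefore predicted by the Zilber--Pink conjecture for variations of mixed Hodge structure; see \cite{Kli,BU}. A proof of Zilber--Pink for mixed Shimura varieties has been announced in \cite{OAI}. Variations of level at least three in general lie outside that setting.

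Our proof uses neither heights nor point counting. It continues the $p$-adic approach to Manin--Mumford of Coleman \cite{Col} and Buium \cite{Bui}, which treats ramified and unramified points separately. That approach has been extended to Zilber--Pink for curves in tori and in abelian varieties by Dogra \cite{Dog} and Dogra and Pandit \cite{DP}, who also make use of functional transcendence. In our situation the Hodge filtration moves, and the $p$-adic functions involved are not abelian integrals.

\subsection{Summary}

In Section \ref{sec:setting} we recall the extension attached to $\Gamma$ and its $p$-adic realization. A relation among the cycles at $s$ forces a Frobenius-invariant solution of the Gauss--Manin connection to lie in a step of the Hodge filtration, at every $p$-adic conjugate of $s$. The main technical result, Theorem \ref{thm:degree}, bounds the number of such points independently of the relation.

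In Section \ref{sec:functional} we show, using the Ax--Schanuel theorem, that many distinct moving points cannot share one such solution. This statement does not involve the coefficients of the relation, which is why we never have to bound them.

Section \ref{sec:boundary} deals with points near the boundary of a residue disc. We count the zeros of a solution in two ways, and conclude that such a point has many conjugates close to it. In Section \ref{sec:degree} we apply Section \ref{sec:functional} to these conjugates, and to Frobenius conjugates, to prove Theorem \ref{thm:degree}. The results of the introduction are deduced in Section \ref{sec:final}.

\subsection{Notation}

We normalize the valuation of $\C_p$ by $v(p)=1$ and put $|x|=p^{-v(x)}$. We write $\Qur\subset\Qpb$ for the maximal unramified extension of $\Q_p$, and fix $\sigma\in\Gal(\Qpb/\Q_p)$ lifting the Frobenius. The norm of a vector is the maximum of the norms of its entries. Zeros of analytic functions are counted with multiplicity.

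\section{Recollections on cycles and their realizations}\label{sec:setting}

\subsection{Our setting}

We keep the data of Theorem \ref{thm:main}. Choose $Z_1,\dots,Z_r\in\Gamma$ whose classes form a basis of $\cl_V(\Gamma)$; we may assume $r\geq1$. For $\lambda\in\Q^r$ put $Z_\lambda=\sum\lambda_iZ_i$. We are free to remove finitely many points from $S$ and to pass to finite covers, because pull-back on $H^1(S,V)$ is injective.

Let $T\subset X$ be the union of the supports of representatives of the $Z_i$. After shrinking $S$, the Gysin sequence for $X\setminus T$, pulled back along the $Z_i$ and pushed out to $V$, gives an extension
\begin{equation}\label{eq:ext}
0\longrightarrow V\longrightarrow E\longrightarrow\Q^r\longrightarrow0
\end{equation}
in Betti, de Rham and $p$-adic \'etale cohomology. Its class is $(\cl_V(Z_i))_i$. Put $N=\rk E$.

By resolution of singularities and semistable reduction, we may assume that the families involved, including $X\setminus T$, have semistable compactifications over the smooth completion $\overline S$. We may also assume that the Zariski closure $G_E$ of the monodromy group of $E_\C$ is connected. All these data, a basis of $\Gamma$, and the points of $\overline S\setminus S$, which we call \emph{cusps}, are defined over a finitely generated field $k\subset\C$. We use the same letters $E$ and $V$ for the de Rham realizations. They are filtered vector bundles on $\overline S$ with logarithmic connections whose residues are nilpotent. The \'etale realizations are denoted by $E_p$ and $V_p$.

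Let $\alpha\leq-1$ be the least integer with $\operatorname{gr}_F^\alpha V\neq0$. Thus $V$ has level at least three if and only if $\alpha\leq-2$. For $b\leq0$ we have $E/F^bE=V/F^bV$. Large monodromy implies $\rk V\geq4$, so $\rk(V/F^0V)\geq2$.

\begin{lemma}\label{lem:group}
Let $\sV\subset\sE$ be fibers of $V_\C\subset E_\C$. The unipotent radical of $G_E$ is the whole of $\Hom(\sE/\sV,\sV)$. Consequently every nonzero $G_E$-stable subspace of $\sE$ contains $\sV$.
\end{lemma}

\begin{proof}
The group $G$ is semisimple \cite[4.2.9]{Del}. So the unipotent radical is the kernel of $G_E\to G$, and is a $G$-submodule of $\Hom(\C^r,\sV)$. Since $\sV$ is irreducible, a proper submodule kills some nonzero $\lambda\in\C^r$. The corresponding extension of $\C$ by $\sV$ is then a representation of $G$, so it splits. This contradicts the independence of the classes $\cl_V(Z_i)$. The second assertion follows from the first and the irreducibility of $\sV$.
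\end{proof}

We cover $\overline S$ by finitely many affine \emph{charts} $U$ over $k$ on which $V$, $E$ and their graded pieces are free. We take each chart to contain at most one cusp, and to carry an \'etale coordinate $z$ which vanishes at that cusp and nowhere else. Put $\partial=z\,d/dz$. On each chart fix a linear form $\ell$ on $E$ that vanishes on $F^{\alpha+1}E$ but not on $V$. There is a matrix $W$ of regular functions on $U$ such that
\begin{equation}\label{eq:wronskian}
\bigl(\ell(e),\partial\ell(e),\dots,\partial^{N-1}\ell(e)\bigr)^{t}=We
\end{equation}
for every horizontal section $e$. The generic kernel of $W$ is the largest subconnection of $E$ contained in $\ker\ell$. Hence $\det W\neq0$ by Lemma \ref{lem:group}.

\subsection{Frobenius structures}\label{sec:frob}

By Cassels' embedding theorem \cite{Cas}, there are arbitrarily large primes $p$ and embeddings $k\hookrightarrow\Q_p$ for which all the above data have good reduction, and each $\det W$ is nonzero modulo $p$. We fix one with $p$ large, and an isomorphism $\C_p\simeq\C$ over $k$.

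For a chart $U$, let $R$ be the $p$-adic completion of its coordinate ring over $\Z_p$, and $U^{\mathrm{an}}$ the affinoid with ring $R[1/p]$. Let $\varphi$ be the lift of Frobenius to $R$ with $\varphi(z)=z^p$. A residue disc of $U^{\mathrm{an}}$ has the coordinate $t=z$ if it contains a cusp. Otherwise it has the coordinate $t=z/\zeta-1$, where $\zeta\in\Qur$ is a Teichm\"uller representative. We define the \emph{depth} of a point by
\[
\delta(s)=v(t(s))\in(0,\infty].
\]
Points of small depth are close to the boundary of their disc. We write $\Sol_s(E)$ for the $\Qur$-space of horizontal sections of $E$ that are analytic on the whole residue disc of $s$, and likewise $\Sol_s(V)$.

We use the following standard facts.
\begin{itemize}
\item[(P1)] Over $\Z_p$, the sequence \eqref{eq:ext} is an exact sequence of logarithmic Fontaine--Laffaille modules. In particular there are horizontal isomorphisms $\Phi:\varphi^*E\to E$ over $R[1/p]$ which preserve $V$ and induce the identity on $E/V$. The map $p^{-\alpha}\Phi$ preserves the lattice of $V$, and the kernel of its reduction modulo $p$ is $\varphi^*F^{\alpha+1}V$. See \cite[\S\S II, VI]{Fal89}, and \cite{LYZ} for the logarithmic case.
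\end{itemize}
The formula $\bF(e)=\Phi(\varphi^*(\sigma e))$ defines a $\sigma$-semilinear bijection of $\Sol_s(E)$.
\begin{itemize}
\item[(P2)] Let $L/\Q_p$ be finite and $s\in S(L)$. The representation $E_{p,s}$ is semistable. The kernel of the monodromy operator on $D_{\mathrm{st}}(E_{p,s})\otimes\Qur$, with its Frobenius, is $(\Sol_s(E),\bF)$. Its map to $D_{\mathrm{dR}}(E_{p,s})\otimes_L\Qpb=E_s\otimes_L\Qpb$ is evaluation at $s$. These identifications are compatible with \eqref{eq:ext}. See \cite{HK,Fal02,Yam}.
\item[(P3)] The only $\bF$-invariant element of $\Sol_s(V)$ is zero. Indeed, $V$ is pure of weight $-1$, and its local invariants at a cusp have weights at most $-1$ \cite[\S10]{Cre}.
\end{itemize}

For $x\in U^{\mathrm{an}}$ and $|u|<1$, let $\theta(x,u)$ be the point in the residue disc of $x$ with coordinate $z(x)(1+u)$. Parallel transport is given by
\begin{equation}\label{eq:taylor}
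e(\theta(x,u))=\sum_{n\geq0}u^nG_n(x)\,e(x),
\end{equation}
where the matrix $G_n$ over $R[1/p]$ describes the action of $\binom{\partial}{n}$ on horizontal sections. Because of the Frobenius structure, $\|G_n\|\rho^n\to0$ for every $\rho<1$.

\subsection{Exceptional points}

\begin{definition}\label{def:exc}
Let $\lambda\in\Q_p^r$ be nonzero. A point $s\in S(\Qpb)$ is \textbf{$\lambda$-exceptional} if there is an $\bF$-invariant $e\in\Sol_s(E)$ lifting $\lambda$ for which one of the following holds:
\begin{itemize}
\item[(I)] $e(s)\in F^0E$;
\item[(II)] $\alpha\leq-2$, $e(s)\in F^{-1}E$, and there is a nonzero $\bF$-stable subspace $\mathcal N\subset\Sol_s(V)$ whose values at $s$ lie in $F^{-1}V$.
\end{itemize}
We call $s$ \textbf{exceptional} if it is $\lambda$-exceptional for some $\lambda$.
\end{definition}

By (P3), $e$ depends only on $\lambda$ and on the residue disc. In both cases $e(s)\in F^{\alpha+1}E$, so $s$ is a zero of the analytic function $\ell(e)$.

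\begin{lemma}\label{lem:cycle}
Let $s\in S(\overline k)$ and $Z\in\Gamma$, with $\cl_V(Z)=\cl_V(Z_\lambda)\neq0$. Suppose that $Z_s$ is rationally trivial, or that $\alpha\leq-2$ and $Z_s$ is algebraically trivial. Then:
\begin{enumerate}
\item the image of $s$ under every $k$-embedding $\overline k\hookrightarrow\Qpb$ is $\lambda$-exceptional;
\item an open subgroup of $\Gal(\overline k/k(s))$ stabilizes a subspace of $E_{p,s}$ which neither contains $V_{p,s}$ nor is contained in it.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E_\lambda\subset E$ be the preimage of $\Q\lambda$. Since $V_p$ has no geometric invariants, $H^1(S_k,V_p)$ injects into $H^1(S_{\overline k},V_p)$. So the \'etale Abel--Jacobi class of $Z_s$ with values in $V_{p,s}$ is the class of the extension $E_{\lambda,p,s}$. We work over a finite extension of $k(s)$ over which the equivalence is defined.

If $Z_s$ is rationally trivial, the extension splits. A Galois-invariant lift of $\lambda$ spans a subspace as in (2), and by (P2) it gives a section $e$ as in (I).

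If $Z_s$ is algebraically trivial, it is the image of a divisor of degree zero on a smooth projective curve under a correspondence. Let $J$ be the Jacobian of this curve, and $0\to V_pJ\to M\to\Q_p\to0$ the Kummer extension of the divisor. We get a morphism of extensions $M\to E_{\lambda,p,s}$. Let $M'\subset V_{p,s}$ be the image of $V_pJ$. If $M'=0$, the extension splits and we conclude as before.

Suppose $M'\neq0$. Over a $p$-adic field, the class of $M$ lies in $H^1_e$ by \cite[Example 3.11]{BK}. So $D_{\mathrm{cris}}(M)$ contains a Frobenius-invariant lift of $1$. Since $D_{\mathrm{dR}}(M)=F^{-1}D_{\mathrm{dR}}(M)$, its image is a section $e$ with $e(s)\in F^{-1}E$. The representation $M'$ is semistable, and $D_{\mathrm{dR}}(M')\subset F^{-1}V$. The kernel of the monodromy operator on $D_{\mathrm{st}}(M')$ is nonzero and supplies $\mathcal N$. This proves (II). Finally $M'\neq V_{p,s}$ because $\alpha\leq-2$, so the image of $M$ is a subspace as in (2).
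\end{proof}

The next three sections prove the following.

\begin{theorem}\label{thm:degree}
There is a constant $d_0$ such that, for every nonzero $\lambda\in\Q_p^r$, there are at most $d_0$ $\lambda$-exceptional points in $S(\Qpb)$.
\end{theorem}

\section{Excluding functional relations}\label{sec:functional}

In this section we work over $\C$.

\subsection{A differential invariant}

\begin{lemma}\label{lem:invariant}
There is a nonconstant rational function $I$ on $S$ with the following property. If $B$ is a smooth irreducible variety and $\tau,\tau':B\to S$ are dominant maps such that $\tau^*V_\C\simeq\tau'^*V_\C$ as local systems, then $I\circ\tau=I\circ\tau'$.
\end{lemma}

\begin{proof}
By irreducibility, the space of isomorphisms spans a line. By the theorem of the fixed part \cite[4.1.2]{Del}, this line is a Hodge structure of weight zero, hence of type $(0,0)$. So the isomorphisms respect the Hodge filtrations.

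Let $\pi$ be the period map, from the universal cover of $S$ to the variety of flags in $\sV$ of the appropriate type. It is nonconstant. Let $j_n(x)$ be the $n$-jet of the unparametrized curve $\pi$ at a point $x$ where $\pi$ is an immersion. Taking this jet in a chosen frame defines a $\GL(\sV)$-equivariant rational map from the algebraic frame bundle of $V$ to the variety of $n$-jets of curves. Let $J_n$ be the closure of its image. A nonconstant invariant rational function on some $J_n$ descends to a function $I$ as required. By Rosenlicht's theorem, we may therefore suppose that every $J_n$ has a dense orbit, and look for a contradiction.

Take $x$ such that $j_n(x)$ lies in the dense orbit for all $n$. The elements of $\mathfrak{gl}(\sV)$ that induce the velocity of $j_n$ at $x$ form a nonempty affine subspace. These subspaces decrease with $n$, so they have a common element. It defines a vector field on the flag variety which is tangent to the period curve and nonzero at $\pi(x)$.

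Let $\mathfrak s\subset\mathfrak{gl}(\sV)$ be the Lie algebra of elements tangent to the period curve, and $\mathfrak s_0$ the ideal of those vanishing on it. Both are stable under monodromy, hence under $G$. The quotient $\mathfrak s/\mathfrak s_0$ is a nonzero finite-dimensional Lie algebra of vector fields on a disc. By Lie's classification it is one-dimensional, or two-dimensional and nonabelian, or $\mathfrak{sl}_2$.

In the first two cases its automorphism group is solvable, so $G$ acts trivially on it. By complete reducibility, $\mathfrak s\setminus\mathfrak s_0$ contains a $G$-invariant element. This element is a scalar by Schur's lemma. But scalars lie in $\mathfrak s_0$.

In the third case $\mathfrak{sl}_2$ lifts to $\mathfrak s$ by Levi's theorem. The period curve is then locally an orbit of an algebraic action of $\mathrm{SL}_2$, so its Zariski closure has dimension one. That closure is stable under $G$, contrary to Definition \ref{def:large}.
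\end{proof}

\subsection{Points sharing a solution}

We use the Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo in the following form.

\begin{theorem}[{\cite[Theorem A]{BCFN}}]\label{thm:AS}
Let $P\to B$ be an algebraic principal bundle with a flat connection, under a connected group $H$ with perfect Lie algebra, and assume that the horizontal leaves are Zariski dense. If an algebraic subvariety of $P$ contains a positive-dimensional irreducible analytic subset of a leaf whose projection is Zariski dense in $B$, then it has dimension at least $\dim H+1$.
\end{theorem}

The result in \cite{BCFN} is stated for sparse groups. Our $H$ is sparse, since a Zariski dense Lie subalgebra of $\operatorname{Lie}H$ has the same derived algebra as $\operatorname{Lie}H$.

From now on we fix an integer $q>2N\deg I$.

\begin{prop}\label{prop:functional}
Let $\tau_1,\dots,\tau_q\in S(\C[[w]])$ be distinct and nonconstant. Let $\iota_j:\tau_1^*E\to\tau_j^*E$ be horizontal isomorphisms preserving $V$, and let $e$ be a section of $\tau_1^*E$, not necessarily horizontal, with $e(0)\notin V$. Then neither of the following can hold:
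\begin{itemize}
\item[(I)] $\iota_je\in F^0$ for all $j$;
\item[(II)] $\alpha\leq-2$, and there is a section $\nu$ of $\tau_1^*V$ with $\nu(0)\neq0$ such that $\iota_je$ and $\iota_j\nu$ lie in $F^{-1}$ for all $j$.
\end{itemize}
\end{prop}

\begin{proof}
Let $B$ be the Zariski closure of $(\tau_1,\dots,\tau_q)$ in $S^q$, and $d=\dim B$. Replace $B$ by a finite \'etale cover of a resolution, so that the algebraic monodromy group $H$ of $\bigoplus_j\tau_j^*E$ on $B$ is connected. After replacing $w$ by a power, our formal curve lifts to $B$. We also write $\tau_j$ for the maps $B\to S$.

\textbf{Step 1: The monodromy group.} Use $\iota_j(0)$ to identify all the fibers $E_{\tau_j(0)}$ with one space $\sE\supset\sV$. Then $H\subset\GL(\sE)^q$. The image of $H$ in $\GL(\sV)^q$ is semisimple, and the kernel $H_u$ is the unipotent radical. It is a submodule of a sum of nontrivial irreducible modules, so $\operatorname{Lie}H$ is perfect.

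Call two indices $i,j$ equivalent if $\tau_i^*V_\C\simeq\tau_j^*V_\C$ on $B$. Let $\mathcal J$ be a set of representatives, and $m=|\mathcal J|$. By Lemma \ref{lem:invariant}, equivalent indices have the same function $I\circ\tau_j$. So each class has at most $\deg I$ elements, and contributes at most one to the dimension of $B$. Thus
\begin{equation}\label{eq:m}
m>2N\qquad\text{and}\qquad d\leq m.
\end{equation}
By Lemma \ref{lem:group}, $H_u$ surjects onto $\Hom(\sE/\sV,\sV)$ in each factor. For $j\in\mathcal J$ these are isotypic $H$-modules of pairwise distinct types, so $H_u$ surjects onto their product. In particular, for every $\varepsilon\in\sE\setminus\sV$ the homomorphism
\begin{equation}\label{eq:surj}
H_u\longrightarrow\sV^{\mathcal J},\qquad h\longmapsto(h_j\varepsilon-\varepsilon)_{j\in\mathcal J}
\end{equation}
is surjective.

\textbf{Step 2: A lower bound.} Consider tuples of frames $g_j:\sE\to E_{\tau_j(x)}$ with $x\in B$. Let $P$ be the Zariski closure of the horizontal leaf through the chosen identifications. As the connection has regular singularities, $P$ is a principal $H$-bundle over $B$. Along the horizontal lift of our formal curve we have $\iota_j=g_jg_1^{-1}$.

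In case (I), let $Q\subset P$ be the constructible set of frames for which there is $\varepsilon\in\sE\setminus\sV$ with $g_j\varepsilon\in F^0$ for all $j$. In case (II), ask instead for $\varepsilon\in\sE\setminus\sV$ and a nonzero $\eta\in\sV$ with $g_j\varepsilon,\ g_j\eta\in F^{-1}$ for all $j$. The lifted formal curve lies in $\overline Q$, as we see by taking $\varepsilon=g_1^{-1}e$ and $\eta=g_1^{-1}\nu$. It therefore lies in a positive-dimensional analytic branch of the intersection of $\overline Q$ with the leaf. This branch has Zariski dense projection to $B$. By Theorem \ref{thm:AS},
\begin{equation}\label{eq:lower}
\dim Q\geq\dim H+1.
\end{equation}

\textbf{Step 3: An upper bound.} We have $\dim P=\dim H+d$. In case (I), fix $\varepsilon$. By \eqref{eq:surj}, the conditions on $g_j\varepsilon$ have codimension at least $m\rk(V/F^0V)\geq2m$ in each $H_u$-orbit. Letting $[\varepsilon]$ vary in $\PP(\sE)$, we get
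\[
\dim Q\leq\dim H+d-2m+N-1.
\]

In case (II), fix $\varepsilon$ and $\eta$. Choose $d$ indices for which $(\tau_j):B\to S^d$ is dominant. The group $H$ surjects onto the corresponding product $G^d$. Since $G\eta$ spans $\sV$ and $F^{-1}V\neq V$, the conditions on $g_j\eta$ have codimension at least $d$ in each fiber of $P$. They are invariant under $H_u$. By \eqref{eq:surj}, the conditions on $g_j\varepsilon$ have codimension at least $m$ in each $H_u$-orbit. Letting $[\varepsilon]$ and $[\eta]$ vary, we get
\[
\dim Q\leq\dim H+d-d-m+2N-2.
\]
In view of \eqref{eq:m}, both bounds contradict \eqref{eq:lower}.
\end{proof}

\section{Relations near the boundary of a residue disc}\label{sec:boundary}

In this section we fix a chart. Constants may depend on the chart, but not on the residue disc or on $\lambda$. Our goal is the following.

\begin{prop}\label{prop:cluster}
There are $\rho<1$ and $\delta_0>0$ such that every exceptional point $s$ with $\delta(s)<\delta_0$ has at least $q$ distinct conjugates over $\Qur$ of the form $\theta(s,u)$ with $|u|\leq\rho$.
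\end{prop}

We will use repeatedly the following observation. Let $h\in R$ have nonzero reduction. That reduction vanishes to order at most some $m_h$ at every point of the special fiber. So in every residue disc, one of the first $m_h+1$ coefficients of $h$ as a series in $t$ is a unit. It follows that
\begin{equation}\label{eq:gauss}
0\leq v(h(s))\leq m_h\delta(s)\qquad\text{whenever } m_h\delta(s)<1.
\end{equation}

\subsection{Bounded solutions on the generic disc}

Let $\cK$ be the completion of the fraction field of $R$ for the Gauss norm. It is a discretely valued field whose residue field is the function field of the special fiber. Let $V^{\min}\subset V\otimes\cK$ be the part of smallest Frobenius slope.

\begin{lemma}\label{lem:slope}
The slope of $V^{\min}$ is $\alpha$, and $V^{\min}\cap F^{\alpha+1}=0$.
\end{lemma}

\begin{proof}
Let $\Phi_0$ be the reduction of $p^{-\alpha}\Phi$ modulo $p$, over the residue field of $\cK$. Put $C_0=V/pV$ and $C_{i+1}=\Phi_0(\varphi^*C_i)$. Each $C_i$ is stable under the connection, because $\Phi_0$ is horizontal and $d\varphi\equiv0\pmod p$. Since $\det W$ is nonzero modulo $p$, no nonzero subconnection of $V/pV$ lies in $\ker\ell$. So if $C_i\neq0$, then $C_i\not\subset F^{\alpha+1}$, and $C_{i+1}\neq0$ by (P1).

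Thus $\Phi_0$ is not nilpotent. This means that $p^{-\alpha}\Phi$ has a nonzero unit-root part, which is $V^{\min}$. The map $\Phi_0$ is injective on the Frobenius pull-back of the reduction of $V^{\min}$, and kills $\varphi^*F^{\alpha+1}$. So this reduction meets $F^{\alpha+1}$ trivially, and so does $V^{\min}$.
\end{proof}

Let $\Omega$ be a complete valued extension of $\cK$. A vector $y\in E\otimes\Omega$ determines the horizontal section $\sum_nu^nG_ny$ on the generic disc $|u|<1$. We call $y$ \emph{bounded} if $\sup_n|G_ny|<\infty$.

\begin{lemma}\label{lem:bounded}
The only bounded vector in $F^{\alpha+1}E\otimes\Omega$ is zero.
\end{lemma}

\begin{proof}
Following \cite{ChT,Tsu}, an overconvergent $F$-isocrystal $\mathcal M$ on a curve is called \emph{pure of bounded quotient} if the bounded vectors of $\mathcal M^\vee\otimes\cK$ are exactly those in its part of smallest slope. We use Tsuzuki's theorem \cite[\S3]{Tsu}: every nonzero $\mathcal M$ has a subobject $\mathcal P$ which is pure of bounded quotient, and such that all generic slopes of $\mathcal M/\mathcal P$ are smaller than the largest generic slope of $\mathcal M$.

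Apply this to $\mathcal M=E^\vee$. By Lemma \ref{lem:slope}, and since $E/V$ has slope $0>\alpha$, the part of $E\otimes\cK$ of smallest slope is $V^{\min}$. The annihilator of $\mathcal P$ is a sub-isocrystal of $E$ with all slopes greater than $\alpha$, so it does not contain $V$. It has unipotent monodromy at the cusps, and so extends to a logarithmic subconnection on $\overline S$ by \cite[Theorem 6.4.5]{Ked}. By rigid GAGA it is algebraic. By Lemma \ref{lem:group} it is zero.

Thus $\mathcal P=E^\vee$, and the bounded vectors of $E\otimes\cK$ are those of $V^{\min}$. Every finite-dimensional $\cK$-subspace of $\Omega$ has an orthogonal basis. So the bounded vectors of $E\otimes\Omega$ are those of $V^{\min}\otimes\Omega$. We conclude by Lemma \ref{lem:slope}.
\end{proof}

\subsection{Counting zeros}

The first count is an upper bound on a whole disc. It is a uniform version of Dwork's estimate for logarithmic growth.

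\begin{lemma}\label{lem:upper}
There is a constant $C_1$ with the following property. Let $e$ be a nonzero $\bF$-invariant horizontal section of $E$ on a residue disc, and let $0<\delta\leq1/p$. Then $\ell(e)$ has at most $C_1/\delta$ zeros of depth at least $\delta$.
\end{lemma}

\begin{proof}
Write $\|\cdot\|_\delta$ for the supremum norm on the disc $v(t)\geq\delta$; on functions it is multiplicative. Put $h=\ell(e)$. In the coordinates $t$, the map $\varphi$ is $t\mapsto t^p$ or $t\mapsto(1+t)^p-1$. So it sends points of depth at least $\delta/p$ to points of depth at least $\delta$. The equation $e=\Phi(\varphi^*(\sigma e))$ gives
\[
\|e\|_{\delta/p}\leq C\|\sigma e\|_\delta=C\|e\|_\delta ,
\]
where $C$ bounds the entries of $\Phi$.

The operator $\partial$ increases $\|\cdot\|_\delta$ by a factor at most $p$. By the observation preceding \eqref{eq:gauss}, $\|\det W\|_\delta$ is bounded below independently of the disc and of $\delta$. Hence \eqref{eq:wronskian} gives $\|e\|_\delta\leq C'\|h\|_\delta$. Since $\ell$ has integral coefficients, we obtain $\|h\|_{\delta/p}\leq CC'\|h\|_\delta$, and $h\neq0$. If $h$ has $n$ zeros of depth at least $\delta$, its Newton polygon gives
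\[
p^{n\delta(1-1/p)}\leq\|h\|_{\delta/p}/\|h\|_\delta\leq CC'.\qedhere
\]
\end{proof}

The second count is a lower bound near one point.

\begin{lemma}\label{lem:lower}
For every $M$ there are $\rho<1$ and $\delta_0>0$ with the following property. Let $\delta(s)<\delta_0$, and let $e\in\Sol_s(E)$ be nonzero with $e(s)\in F^{\alpha+1}E$. Then $u\mapsto\ell(e)(\theta(s,u))$ has at least $M$ zeros in $|u|\leq\rho$.
\end{lemma}

\begin{proof}
Suppose not. Then there are $s_i$ and $e_i$ as in the statement, with $\delta(s_i)\to0$, such that $h_i(u)=\ell(e_i)(\theta(s_i,u))$ has fewer than $M$ zeros in $|u|\leq1-1/i$. Rescale by elements of $\C_p$ so that $|e_i(s_i)|=1$.

Fix a nonprincipal ultrafilter. Let $\Omega$ be the complete valued field of bounded sequences in $\C_p$ modulo those that tend to zero along it. By \eqref{eq:gauss}, evaluation at the $s_i$ is an isometry $R\to\Omega$, so it extends to $\cK$. The vectors $e_i(s_i)$ define a vector $y\in F^{\alpha+1}E\otimes\Omega$ of norm one. Let $e_\infty=\sum u^nG_ny$, and write $\ell(e_\infty)=\sum c_nu^n$. By \eqref{eq:taylor}, $c_n$ is the class of the sequence of $n$-th coefficients of the $h_i$.

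We claim that $|c_n|\leq\max_{m<M}|c_m|$ for all $n$. Otherwise there are $n\geq M$ and $\rho<1$ with $|c_n|\rho^n>|c_m|\rho^m$ for all $m<M$. The same inequalities hold for the coefficients of $h_i$, for infinitely many $i$. Each such $h_i$ has at least $M$ zeros in $|u|\leq\rho$, a contradiction.

So $\ell(e_\infty)$ is bounded on the generic disc, and so are its images under powers of $\partial=(1+u)\,d/du$. The entries of $W^{-1}$ lie in $\cK$, so their expansions on the generic disc are bounded too. By \eqref{eq:wronskian}, $e_\infty$ is bounded. This contradicts Lemma \ref{lem:bounded}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cluster}]
Apply Lemma \ref{lem:lower} with $M\geq qC_1$. Decrease $\delta_0$ so that $\delta_0\leq1/p$ and $\rho<p^{-\delta_0}$. Let $s$ be exceptional of depth $\delta<\delta_0$, and let $e$ be as in Definition \ref{def:exc}.

Let $O$ be the orbit of $s$ under $\Gal(\Qpb/\Qur)$. The extension $\Qur(s)/\Qur$ contains an element of valuation $\delta$, so $|O|\geq1/\delta$. All points of $O$ lie in the same residue disc and have depth $\delta$. Since $e$ is defined over $\Qur$, we have $e(s')\in F^{\alpha+1}E$ for all $s'\in O$.

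The discs $\{\theta(s',u):|u|\leq\rho\}$, for $s'\in O$, are pairwise equal or disjoint, and consist of points of depth $\delta$. Each contains at least $M$ zeros of $\ell(e)$. By Lemma \ref{lem:upper} there are at most $C_1/(M\delta)$ distinct such discs. The Galois group permutes them transitively. So each contains at least $M/C_1\geq q$ points of $O$.
\end{proof}

\section{Proof of the degree bound}\label{sec:degree}

We continue with a fixed chart and with $\rho,\delta_0$ as in Proposition \ref{prop:cluster}. We may increase $\rho$ so that $\rho\in p^{\Q}$ and $p^{-\delta_0}\leq\rho<1$. The \emph{residue degree} of a point is the degree over $\mathbb F_p$ of its reduction.

\begin{prop}\label{prop:finite}
There are only finitely many exceptional points $s\in U^{\mathrm{an}}(\Qpb)$ such that $\delta(s)<\delta_0$ or $s$ has residue degree at least $q$.
\end{prop}

\begin{proof}
Suppose that there are infinitely many. We may assume that they all satisfy the same alternative (I) or (II) of Definition \ref{def:exc}. Put $b=0$ for (I) and $b=-1$ for (II). For each such $s$ take the section $e$ of the definition, and for (II) choose a nonzero $\nu\in\mathcal N$. We may also assume that all our points fall under one of the two cases below.

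Let $\mathcal T$ be the affinoid of tuples $(x,u_2,\dots,u_q)$ with $x\in U^{\mathrm{an}}$ and $|u_j|\leq\rho$. In each case we construct analytic maps $\tau_j:\mathcal T\to U^{\mathrm{an}}$, with $\tau_1=x$, and horizontal isomorphisms $\iota_j:\tau_1^*E\to\tau_j^*E$ preserving $V$. We also attach to each $s$ a point of $\mathcal T$ with $x=s$, at which the $\tau_j$ are distinct Galois conjugates of $s$, and
\begin{equation}\label{eq:shared}
\iota_je(s)\in F^b\ \text{ for all }j,\qquad\text{and for (II) also }\ \iota_j\nu(s)\in F^{-1}\ \text{ for all }j.
\end{equation}

\textbf{Case 1: $\delta(s)<\delta_0$.} Put $\tau_j=\theta(x,u_j)$, and let $\iota_j$ be the parallel transport \eqref{eq:taylor}. Proposition \ref{prop:cluster} gives a point of $\mathcal T$ at which the $\tau_j$ are distinct conjugates $s_j$ of $s$ over $\Qur$. We have $\iota_je(s)=e(s_j)$, which is a conjugate of $e(s)$. The same applies to $\nu$. This proves \eqref{eq:shared}.

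\textbf{Case 2: $\delta(s)\geq\delta_0$ and $s$ has residue degree at least $q$.} Put $\tau_{j+1}=\theta(\varphi(\tau_j),u_{j+1})$. Let $\iota_{j+1}$ be $\iota_j$, followed by $\Phi^{-1}$, followed by parallel transport from $\varphi(\tau_j)$ to $\tau_{j+1}$.

The points $s_j=\sigma^{j-1}s$ have distinct reductions. They do not lie in the disc of a cusp, since cusps are rational. Writing $z(s_j)=\zeta(1+t)$, we get
\[
\frac{z(s_{j+1})}{z(s_j)^p}=\frac{1+\sigma t}{(1+t)^p},
\]
which differs from $1$ by at most $p^{-\delta_0}\leq\rho$. So there is a point of $\mathcal T$ at which $\tau_j=s_j$ for all $j$. By the definition of $\bF$, for every $y\in\Sol_s(E)$ we have
\[
\iota_j\,y(s)=\sigma^{j-1}\bigl((\bF^{1-j}y)(s)\bigr).
\]
Since $e$ is fixed by $\bF$ and $\bF\mathcal N=\mathcal N$, this proves \eqref{eq:shared}.

\textbf{Conclusion.} Each $s$ now gives a point of $\mathcal T\times\PP^{N-1}$, by adjoining $[e(s)]$. For (II) we adjoin $[\nu(s)]$ as well, in a second projective space. This product is covered by finitely many affinoids, and \eqref{eq:shared} defines a closed analytic subset of it. Affinoid algebras are Noetherian. So over $\C_p$ there is an irreducible closed analytic subset $\mathcal A$ of one of these affinoids in which infinitely many of our points form a Zariski dense set. The conditions \eqref{eq:shared} hold on all of $\mathcal A$.

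Each $\tau_j$ is nonconstant on $\mathcal A$, because a given value of $\tau_j$ is conjugate to only finitely many points $s$. Hence there is a smooth point of $\mathcal A$ at which the $\tau_j$ are distinct, lie in $S$ and have nonzero differentials, and at which $[e]\notin\PP(V)$. Indeed, each of these is a nonempty Zariski open condition. Take a smooth formal curve in $\mathcal A$ through this point whose tangent direction is not killed by any $d\tau_j$. Under $\C_p\simeq\C$, it contradicts Proposition \ref{prop:functional}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
It suffices to work in one chart. By Proposition \ref{prop:finite}, outside a finite set independent of $\lambda$, every exceptional point has depth at least $\delta_0$ and residue degree less than $q$. These points lie in finitely many closed discs.

On each of these discs, the functions $\ell(e)$, for $e$ horizontal on the surrounding residue disc, form a finite-dimensional subspace of a Tate algebra. The number of zeros of a nonzero element of such a subspace is uniformly bounded. Indeed, after scaling the element to norm one, its reduction is a polynomial in a fixed finite-dimensional space.

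Now fix $\lambda$. By (P3), all the $\lambda$-exceptional points in one disc are zeros of the same function $\ell(e)$. This function is nonzero by \eqref{eq:wronskian}. The theorem follows.
\end{proof}

\section{Specialization}\label{sec:final}

The last ingredient is the following result.

\begin{theorem}[Cadoret--Tamagawa, {\cite[Theorem 1.1]{CT}}]\label{thm:CT}
Let $S$ be a smooth geometrically connected curve over a finitely generated field $k$ of characteristic zero. Consider a continuous $p$-adic representation of $\pi_1(S)$ such that the image of $\pi_1(S_{\overline k})$ has perfect Lie algebra. For each $d$, there are only finitely many closed points $s$ of degree at most $d$ for which the image of $\Gal(\overline k/k(s))$ is not open in the image of $\pi_1(S)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Call $s\in S(\C)$ bad if one of the two assertions fails at $s$ for some $Z\in\Gamma$ with $\cl_V(Z)\neq0$.

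First let $s\in S(\overline k)$ be bad. Rational and algebraic triviality over $\C$ imply the same over $\overline k$, so Lemma \ref{lem:cycle} applies for some nonzero $\lambda\in\Q^r$. The $k$-embeddings of $k(s)$ in $\Qpb$ give $[k(s):k]$ distinct points, all $\lambda$-exceptional for this same $\lambda$. By Theorem \ref{thm:degree},
\[
[k(s):k]\leq d_0.
\]

By Lemma \ref{lem:group}, the Lie algebra of the geometric monodromy group of $E_p$ is an extension of a semisimple Lie algebra by $\Hom(\Q_p^r,V_p)$, and it is perfect. A subspace which is stable under an open subgroup of the image of $\pi_1(S)$, and is not contained in $V_p$, must therefore contain $V_p$. By Lemma \ref{lem:cycle}(2), the Galois image at $s$ is not open. Theorem \ref{thm:CT} now shows that $S(\overline k)$ contains only finitely many bad points.

Finally, a point of $S(\C)\setminus S(\overline k)$ is a geometric generic point of $S_k$. If it were bad, the same cycle $Z$ would be rationally, or algebraically, trivial on the geometric generic fiber. By specialization every point of $S(\overline k)$ would be bad, which we have just excluded.
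\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pencil}]
Let $S\subset\PP^1$ parametrize the smooth members of the pencil, and let $V$ be the variation with fibers
\[
H^{2a-1}(X_s,\Q(a))\big/H^{2a-1}(Y,\Q(a)).
\]
It is isomorphic to the vanishing cohomology, and it has level at least three when the degree is large. Its monodromy is Zariski dense in the symplectic group by the theorem of Kazhdan and Margulis \cite[Th\'eor\`eme 5.10]{WeilI}. If the level is at least three, Griffiths transversality and irreducibility show that $F^{-1}V\neq F^0V$, so $\rk V\geq4$. Hence $V$ has large monodromy.

A primitive class of degree $2a$ restricts to zero on each $X_s$. The resulting map from the primitive cohomology $H^{2a}(Y,\Q(a))_{\mathrm{prim}}$ to $H^1(S,V)$ is injective \cite[\S5]{Katz}. So $\cl_V$ is injective on the span of the $Z_i$, and Theorem \ref{thm:main}(2) applies.
\end{proof}

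\begin{remark}
We end with some comments on the scope of the result.

1. Some hypothesis on $V$ is necessary. A non-torsion section of a non-isotrivial elliptic surface takes torsion values infinitely often. We do not treat reducible $V$, or variations of rank at least four that come from Shimura curves. For the latter, Lemma \ref{lem:invariant} fails because of Hecke correspondences.

2. The Hodge-theoretic form of Zilber--Pink predicts more, namely finiteness of the set where the complex Abel--Jacobi images of the cycles become dependent. We do not prove this. Our argument needs the relation to hold at the conjugates of $s$, and this is where we use that it is a relation among cycles.

3. The set $\Sigma$ is not determined effectively, since Theorem \ref{thm:CT} rests on Faltings' theorems.
\end{remark}

\end{document}
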